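\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title{On the facets of the traveling salesman polytope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The {\em traveling salesman polytope} $Q_n$ is the convex hull of the Hamilton cycles of the complete graph $K_n$. Many families of its facets have been discovered since the 1950s. How many facets does it have altogether? We show that the answer is $n^{(\frac12+o(1))n^2}$. Consequently the subtour, comb and clique tree inequalities, and even all the inequalities with integer coefficients of size at most $n^{1-\epsilon}$, account for a negligible share of the facets. The proof resembles in outline the layer-by-layer method with which Linial and Luria produced many vertices of the tristochastic polytope.

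We also show that the asymmetric traveling salesman polytope has $n^{(1+o(1))n^2}$ facets, and we close with some open questions.
\end{abstract}

\section{Introduction}

Let $Q_n\subset\mathbb R^{\binom n2}$ be the convex hull of the incidence vectors of the Hamilton cycles of $K_n$. Write $\delta(U)$ for the set of edges with exactly one end in $U$. The vertices of $Q_n$ are the nonnegative integer solutions of
$$\sum_{e\in\delta(\{i\})}x_e=2\quad\text{for } 1\le i\le n$$
and of the {\em subtour inequalities} \cite{DFJ}
$$\sum_{e\in\delta(U)}x_e\ge2\quad\text{for } 2\le|U|\le n-2.$$
Gr\"otschel and Padberg \cite{GP} proved the following.

\begin{theorem}
For $n\ge4$, every subtour inequality defines a facet of $Q_n$.
\end{theorem}

There are many other facets, and our subject is their total number $\phi_n$. For $n=6,7,8,9$ it equals $100$, $3437$, $194187$ and $42104442$, see \cite{CR}. The comb inequalities \cite{GP} and the more general clique tree inequalities \cite{GPu} define facets. Each of them is specified by two families of disjoint sets, so there are $e^{O(n\log n)}$ of them. Inequalities indexed by graphs, such as the hypohamiltonian ones \cite{Gr}, number at most $2^{\binom n2}$. We know of no earlier lower bound on $\phi_n$ that goes beyond $e^{O(n^2)}$.

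For $0/1$-polytopes at large, the question of how many facets there can be was raised by Fukuda and by Ziegler, see \cite{Z}. B\'ar\'any and P\'or \cite{BP} showed that the number can be superexponential in the dimension $D$, and Castillo and Ferroni \cite{CF} recently reached $(D-O(\log D))!$. By a theorem of Billera and Sarangarajan \cite{BS}, every $0/1$-polytope occurs as a face of an asymmetric traveling salesman polytope. However, such embeddings spend at least one city on each coordinate. With $n$ cities they give faces of dimension $O(n)$, which have $e^{O(n\log n)}$ facets.

We prove (Theorem~\ref{main}) that $\log\phi_n=(\frac12+o(1))n^2\log n$. Section~\ref{directed} settles the same question for directed tours.

\subsection{Background material}

A {\em tour} of a loopless multigraph $G$ is a Hamilton cycle, which we identify with its incidence vector. The convex hull of the tours is denoted $P(G)$. If $G$ is a simple graph on $n$ vertices, then $P(G)$ is a face of $Q_n$. We write $[m]=\{1,\dots,m\}$, and $|z|$ for the number of ones in a $0/1$ vector $z$. Logarithms are natural unless a base is shown.

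We use two standard facts. A face of a face is a face. Also, a polytope has at least as many facets as any nonempty face $F$, since every facet of $F$ is the intersection of $F$ with a facet of the polytope.

The upper bound on $\phi_n$ is a routine variant of a volume argument of B\'ar\'any, see \cite{Z,FKR}. Let $P$ be a $0/1$-polytope of dimension $D\ge1$ whose vertices have at most $w$ ones. Project it isomorphically onto a suitable set of $D$ coordinates. The image lies in the simplex $\{x\ge0,\ \sum x_i\le w\}$, whose volume is $w^D/D!$. Triangulate the image without adding vertices. Each simplex has volume at least $1/D!$, so there are at most $w^D$ simplices. Each facet of the image is spanned by a facet of one of them. This proves

\begin{theorem}\label{upper}
A $0/1$-polytope of dimension $D\ge1$ whose vertices have at most $w$ ones has at most $(D+1)w^D$ facets. In particular, $\phi_n\le n^{n^2/2}$ for $n\ge4$.
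\end{theorem}

\subsection{Layered polytopes}

\subsubsection{A motivating example and definitions}

Here is a small polytope in which independent choices produce many facets. Its coordinates are $y$ and $t_s,x_{s,1},x_{s,2}$ for $s\in[M]$. For every ``layer'' $s$ and every $z\in\{0,1\}^2$ take the point with
$$t_s=1,\qquad (x_{s,1},x_{s,2})=z,\qquad y=|z|^2,$$
and all other coordinates zero. For each $s$ let $(a_s,b_s)$ be either $(1,3)$ or $(3,1)$. The inequality
$$\sum_s(a_sx_{s,1}+b_sx_{s,2})\ge y$$
is valid, and is tight at three of the four points of each layer. Since $\sum_s t_s=1$, every affine function on the polytope is linear. If such a function vanishes at the tight points, then its coefficient of $y$ determines its three coefficients in every layer. So all $2^M$ inequalities define facets.

With $z\in\{0,1\}^m$, the coefficients in a layer may be any permutation of $1,3,\dots,2m-1$. These vectors are the vertices of a permutohedron. Permutohedra are also the source of the many facets in \cite{CF}.

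To imitate this inside $Q_n$ we shall have to compute $|z|^2$ in binary. The computation brings in many further coordinates, whose coefficients must be brought under control. The following definitions prepare for that.

Fix integers $m\ge2$ and $k$ with $2^k\ge m^2$, a finite set $S$, and a nonempty proper subset $\mathcal L\subset S$. The elements of $\mathcal L$ are called {\em layers}, and the other elements of $S$ are {\em idle}. Let $\iota(s)$ be $1$ for a layer and $0$ otherwise. An {\em input} is a triple $(s,z,u)$, where $s\in S$, $z\in\{0,1\}^m$, and $0\le u<2^k$ is an integer. We always put
$$v=u+|z|^2,$$
and denote the binary digits of $u$ and $v$ by $u_0,\dots,u_{k-1}$ and $v_0,\dots,v_k$.

\begin{definition}
A function of the input is {\em blind} if it does not depend on $s$. It is {\em local} if, once $s$ is fixed, it is constant or is determined by a single bit $z_j$, where $j$ may depend on $s$. The functions $\iota(s)u_i$ and $\iota(s)v_i$ are called {\em marked}.
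\end{definition}

\subsection{A scheme for constructing facets}

Linial and Luria \cite{LL} build vertices of the polytope of tristochastic arrays one layer at a time. They use the top layers to plant a rigid structure, on which the tight constraints have a unique solution. Every later entry is tied to this structure. The remaining layers can therefore be filled freely, and their numbers of choices multiply.

Facets are vertices of the polar polytope, and our scheme has a similar outline. The rigid structure is now provided by the idle inputs and by the free variable $u$. Each layer is tied to it through $|z|^2$, and may carry any permutation of $[m]$.

\begin{proposition}\label{scheme}
Let $X$ be a map from the set of inputs to $\mathbb R^E$ with the following properties.
\begin{enumerate}
\item[(i)] Each coordinate of $X$ is a linear combination of blind, local and marked functions.
\item[(ii)] The marked functions, and the functions $\mathbf 1[s=s_0]\,z_j$ for $s_0\in\mathcal L$ and $j\in[m]$, are linear combinations of the coordinates of $X$.
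\end{enumerate}
Then the convex hull of the image of $X$ has at least $(m!)^{|\mathcal L|}$ facets.
\end{proposition}

\begin{proof}
Choose a permutation $\pi_s$ of $[m]$ for every layer $s$. Define
$$f_\pi(s,z,u)=\sum_{j=1}^m(2\pi_s(j)-1)z_j-(v-u)\quad\text{for } s\in\mathcal L,$$
and $f_\pi=0$ for idle $s$. By (ii), this is a linear function of $X$. Now $v-u=|z|^2$, and the sum of $t$ distinct positive odd numbers is at least $t^2$. Hence $f_\pi\ge0$. Equality holds exactly when $s$ is idle or $z$ is one of $z^{s,0},\dots,z^{s,m}$, where $z^{s,t}$ is the indicator vector of $\{j:\pi_s(j)\le t\}$. So $f_\pi$ defines a nonempty proper face, and different choices of $\pi$ give different faces.

To see that this face is a facet, let $f$ be an affine function that vanishes on it. We show that $f$, viewed as a function of the input, is a multiple of $f_\pi$. A function of one bit is affine, so (i) gives
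$$f(s,z,u)=\Theta(z,u)+a_s(z)+\iota(s)\big(U(u)+V(v)\big).$$
Here $\Theta$ is arbitrary, each $a_s$ is affine, and $U$ and $V$ are linear forms in the digits of their arguments.

Fix an idle $s_0$. Since $f(s_0,z,u)=0$ for all $z$ and $u$, we have $\Theta(z,u)=-a_{s_0}(z)$. Thus for every layer $s$,
$$f(s,z,u)=a'_s(z)+U(u)+V(v),$$
where $a'_s=a_s-a_{s_0}$ is affine.

Next fix one layer $s$. Taking $z=0$, we find that $U(u)+V(u)$ is constant for $0\le u<2^k$, and $u=0$ shows that the constant is zero. Taking $z=z^{s,1}$, we find that $V(u+1)-V(u)$ has the same value, say $-\lambda$, for all $0\le u<2^k$. Hence $V(2^i)=-\lambda2^i$ for $0\le i\le k$. It follows that $V(v)=-\lambda v$ and $U(u)=\lambda u$ identically.

We now have $f=a'_s(z)-\lambda|z|^2$ on every layer $s$. The $m+1$ points $z^{s,t}$ are affinely independent, so the equations $a'_s(z^{s,t})=\lambda t^2$ force $a'_s(z)=\lambda\sum_j(2\pi_s(j)-1)z_j$. Therefore $f=\lambda f_\pi$.
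\end{proof}

Our layers will be disjoint matchings in $K_n$, each with $n^{1-o(1)}$ edges, which together cover almost all the edges. Only $o(n)$ cities will be spent on computing $|z|^2$ and on confining a tour to a single layer. This yields our main result.

\begin{theorem}\label{main}
There is an absolute constant $c_0>0$ such that for all large $n$,
$$\left(\frac{c_0\,n}{\log^5n}\right)^{n^2/2}\le\phi_n\le n^{n^2/2}.$$
\end{theorem}

\section{Proof of Theorem \ref{main}}

In view of Theorem~\ref{upper}, only the lower bound remains. We construct a face of $Q_n$ to which Proposition~\ref{scheme} applies.

\subsection{Imposing equations on a tour}

Subgraphs that a tour must cross in one of a few prescribed ways are familiar from NP-completeness proofs, and they were used to construct faces in \cite{Pa,BS}. We need the following version.

\begin{proposition}\label{one}
Let $G$ be a loopless multigraph on $\nu\ge3$ vertices, and let $A_1,\dots,A_p$ be sets of edges, each of size at least $2$. Assume that every edge which is parallel to another edge lies in one of these sets. Then the convex hull of the tours that have exactly one edge in each $A_i$ is affinely isomorphic to a face of $Q_{\nu'}$, where $\nu'=\nu+2\sum_i|A_i|$.
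\end{proposition}

\begin{proof}
Consider first a single set $A=\{e_1,\dots,e_r\}$, and let $w_i,w_i'$ be the ends of $e_i$. Form $G'$ by deleting $A$, adding a cycle $Z=y_1y_1'y_2y_2'\cdots y_ry_r'$ on new vertices, and adding the edges $w_iy_i$ and $w_i'y_i'$.

Every tour of $G'$ has at least two edges leaving $Z$. So the tours that have exactly two, and that contain all the edges $y_i'y_{i+1}$ (indices modulo $r$), span a face $\Psi$ of $P(G')$. Such a tour contains all of $Z$ except for one edge $y_iy_i'$, and it leaves $Z$ through $w_iy_i$ and $w_i'y_i'$. Replacing this path from $w_i$ to $w_i'$ by $e_i$ is a bijection onto the tours of $G$ with exactly one edge in $A$. The bijection is affine in both directions, since
$$x_{e_i}=x_{w_iy_i}=x_{w_i'y_i'}=1-x_{y_iy_i'}.$$

Apply this step to $A_1,\dots,A_p$ in turn, letting $w_iy_i$ stand for $e_i$ in the later sets. Suppose that the conditions imposed so far correspond to a face $\Phi$ of the current tour polytope. The next step maps $\Psi$ isomorphically into that polytope. The preimage of $\Phi$ is a face of $\Psi$, and its vertices correspond to the tours that also meet the new condition. The final graph is simple and has $\nu'$ vertices.
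\end{proof}

\subsection{The construction}

Let $C$ be a large constant, to be chosen below, and set
$$q=\lceil\log^2n\rceil,\qquad m=\left\lfloor\frac n{\log^5n}\right\rfloor,\qquad K=\left\lfloor\Big(1-\frac C{\log n}\Big)\frac nq\right\rfloor.$$
Also let $b=\lceil\log_2(n+1)\rceil$ and $k=2b$.

\paragraph{The layers.}
Most of the cities are the pairs $(\rho,c)\in[K]\times[q]$. For each $\rho$ we join $(\rho,1),\dots,(\rho,q)$ in this order into a cycle, called {\em ring} $\rho$. We say that $(\rho,c)$ lies in {\em column} $c$. Any two vertices in different rings are joined by a {\em long edge}.

Let $S$ be the set of quadruples $s=(g,h,\alpha,\beta)$ of integers in $[0,2^b)$. We declare $s$ to be a layer if
$$m\mid g,\qquad g+2m<h\le K+1,\qquad 2\le\alpha,\beta\le q-1,\qquad|\alpha-\beta|\ne1.$$
The zero quadruple is idle. With a layer $s$ we associate the long edges
$$e_{s,j}=\{(g+j,\alpha-1),\ (h-j,\beta-1)\},\qquad j\in[m].$$
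The rings $g+1<\dots<g+m<h-m<\dots<h-1$ are distinct. The edge $e_{s,j}$ determines $s$ and $j$: its lower ring gives $g$ and $j$, its upper ring then gives $h$, and its columns give $\alpha$ and $\beta$.

There are at least $(K-2m)^2/(2m)$ choices for $(g,h)$, and at least $(q-3)^2$ for $(\alpha,\beta)$. Hence
\begin{equation}\label{count}
m|\mathcal L|\ge\frac12(K-2m)^2(q-3)^2=\left(1-O\Big(\frac1{\log n}\Big)\right)\frac{n^2}2.
\end{equation}

Given an input $(s,z,u)$, put $z_j'=\iota(s)z_j$. Ring $\rho$ is {\em active} if $\rho\in\{g+j,h-j\}$ for some $j$ with $z_j'=1$. A {\em port} is a triple $(j,\alpha',\beta')\in[m]\times[q]^2$. It is {\em open} if $z_j'=1$ and $(\alpha',\beta')=(\alpha,\beta)$.

\paragraph{The circuit.}
We next describe a Boolean circuit. Its nodes are the binary digits of the input, together with gates, each of which applies some Boolean operation to two earlier nodes. We call a gate local or blind if the {\em pair} of values entering it is local or blind. The circuit has five parts.

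\begin{enumerate}
\item It computes $\iota(s)$, the bits $z_j'$, and the product of each $z'_j$ with any one or two digits of $s$. This takes $b^{O(1)}+O(mb^2)$ gates. Each of them either involves $s$ alone, or combines $z_j$ or $z'_j$ with a function of $s$. So they are local.

\item For each port it computes a {\em control bit}, equal to $1$ iff the port is open. This bit is the AND of $z'_j$ and a function of $s$. Altogether this takes $O(q^2b+mq^2)$ local gates.

\item For each ring it computes a control bit, equal to $1$ iff the ring is active. To do so, take an array with positions $-m,\dots,K$, with $z'_j$ in position $j$ and zeros elsewhere. For $i=0,\dots,b-1$, shift it to the right by $2^i$ places if the digit $g_i$ of $g$ is $1$, padding with zeros. Each new entry has the form $(g_i\wedge y)\vee(\neg g_i\wedge y')$, where $y$ and $y'$ are old entries or zeros. For fixed $s$ one of the two terms is identically zero, so by induction all these gates are local.

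A second array starts with $z_j'$ in position $-j$ and is shifted by $h$ in the same way. The control bit of ring $\rho$ is the OR of the two final entries in position $\rho$. For fixed $s$ at least one of them is identically zero, so this gate is local too. This part has $O(Kb)$ gates.

\item It computes the digits of $v=u+|z|^2$ from $z$ and $u$ alone, with $O(mb+b^2)$ blind gates.

\item It computes the marked functions, each as the AND of $\iota(s)$ and a digit of $u$ or $v$.
\end{enumerate}

By the choice of the parameters the circuit has $O(n/\log n)$ nodes. Since $K\le n/q$, the implied constant does not depend on $C$.

\paragraph{The graph.}
We complete the rings and long edges to a multigraph $G$. For every node of the circuit, every ring and every port we add a pair of new vertices, called its {\em gap}. Arrange the gaps in a cyclic order, and join the second vertex of each gap to the first vertex of the next by a {\em link}. We refer to this cyclic arrangement as the {\em spine}. The remaining edges are as follows.

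\begin{itemize}
\item The gap of an input digit has two parallel edges, labeled by the values $0$ and $1$. The gap of a gate has four parallel edges, labeled by the possible pairs of incoming values. In both cases each edge specifies a value for the node.
\item The two vertices in the gap of ring $\rho$ are joined by a {\em direct edge}. In addition, the first is joined to $(\rho,1)$ and the second to $(\rho,q)$ by {\em parking edges}.
\item The two vertices in the gap of a port $(j,\alpha',\beta')$ are joined by a direct edge. The first is the {\em lower end} of the port, and is joined to all the vertices of column $\alpha'$. The second is the {\em upper end}, and is joined to all the vertices of column $\beta'$. These are the {\em contact edges}.
\end{itemize}

We require a tour to have exactly one edge in each of the following sets.
\begin{itemize}
\item For each node, the parallel edges of its gap.
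\item For each wire from a node to a gate, the edges of the node that specify the value $0$, together with the two edges of the gate whose label has $1$ on this wire.
\item For each port, its direct edge together with the edge of its control gate that specifies the value $1$.
\item For each ring, its direct edge together with the edge of its control gate that specifies the value $0$.
\end{itemize}

These sets have between $2$ and $6$ elements each, and there are $O(n/\log n)$ of them. So in Proposition~\ref{one} we have $\nu'=Kq+O(n/\log n)$. Choose $C$ so that $\nu'\le n$, and then subdivide a link until $\nu'=n$. All the pieces of that link count as links.

Let $\mathcal T$ consist of the tours that meet these requirements, contain all the links, and have exactly two edges leaving each ring. The last two conditions say that certain valid inequalities are tight. Hence the convex hull of $\mathcal T$ is affinely isomorphic to a face of $Q_n$.

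The requirement on a wire says that the same value is recorded at its two ends. So every $T\in\mathcal T$ records the correct evaluation of the circuit on some input, which we call the {\em input of $T$}. The last two requirements say that $T$ omits the direct edge of a port iff the port is open, and that it omits the direct edge of a ring iff the ring is not active.

\subsection{The standard tours}

For every input we define a {\em standard tour} $T(s,z,u)\in\mathcal T$ with that input. It runs along the spine and crosses each gap as follows.

\begin{itemize}
\item At a node it uses the edge that records the evaluation of the circuit.
\item At an active ring, or at a port that is not open, it uses the direct edge.
\item At an inactive ring $\rho$ it uses the parking edges and passes through $(\rho,1),\dots,(\rho,q)$.
\item At an open port $(j,\alpha,\beta)$ it goes from the lower end to $(g+j,\alpha)$, and then the long way around this ring to $(g+j,\alpha-1)$. It takes the edge $e_{s,j}$ to $(h-j,\beta-1)$, goes the long way around that ring to $(h-j,\beta)$, and returns to the upper end.
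\end{itemize}

Every ring is traversed exactly once, so this is indeed a member of $\mathcal T$.

\begin{proposition}\label{face}
The standard tours are the vertices of a face of the convex hull of $\mathcal T$.
\end{proposition}

\begin{proof}
Give the lower end of a port $(j,\alpha',\beta')$ the {\em rank} $j$, and its upper end the rank $2m+1-j$. Define edge weights $\omega$ as follows. A contact edge between an end of rank $r$ and a vertex of ring $\rho$ has weight $-r\rho$. A long edge $\{(\rho,c),(\rho',c')\}$ has weight $\rho\rho'+c+c'$. All other edges have weight zero.

We claim that among the members of $\mathcal T$ with a given input, the standard tour is the unique one of least weight. Let $T$ be any such member, and let $t=\sum_jz_j'$. There are $t$ open ports and $2t$ active rings.

As $T$ has exactly two edges leaving each ring, it contains all but one of the edges of that ring, and leaves it at the two ends of the missing edge. As $T$ contains all the links, each vertex of a gap has exactly one further edge in $T$. It follows that $T$ agrees with the standard tour at the nodes, at the ports that are not open, on the inactive rings, and in the gaps of all the rings. If $t=0$ we are done, so assume that $t\ge1$. In particular, $s$ is a layer.

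Each of the $2t$ ends of the open ports has one contact edge in $T$, and this edge leads to column $\alpha$ or $\beta$ of an active ring. By the definition of a layer, a vertex in column $\alpha$ or $\beta$ has no neighbor along its ring in either of these columns. So no ring receives two contact edges. Hence every active ring is left through exactly one contact edge and one long edge. The contact edges thus give a bijection between $2t$ distinct ranks and the active rings, and the long edges give a perfect matching of the active rings.

The weight of $T$ is a sum of three parts.
\begin{itemize}
\item The part $-\sum r\rho$ is least exactly when the bijection is increasing, by the rearrangement inequality. The increasing bijection sends $j$ to $g+j$ and $2m+1-j$ to $h-j$.
\item The part $\sum\rho\rho'$ is least exactly when the matching is nested, that is, when it pairs $g+j$ with $h-j$. Indeed, let $\rho_-$ and $\rho_+$ be the smallest and the largest active ring. If they are not paired, let $\rho$ and $\rho'$ be their respective partners. Passing to the pairs $\{\rho_-,\rho_+\}$ and $\{\rho,\rho'\}$ lowers the sum by $(\rho_+-\rho)(\rho'-\rho_-)>0$. Now use induction on the remaining rings.
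\item If a ring has its contact edge in column $c$, then it has its long edge in column $c-1$ or $c+1$. So the part $\sum(c+c')$ is at least $t(\alpha+\beta-2)$, with equality exactly when the first alternative holds in every ring.
\end{itemize}
The standard tour minimizes all three parts, and the three equality conditions determine all of its remaining edges. This proves the claim.

The weight of $T(s,z,u)$ is $\sum_jz_j'W_j(s)$, where
$$W_j(s)=(g+j)(h-j)+\alpha+\beta-2-j(g+j)-(2m+1-j)(h-j).$$
This is a polynomial of degree at most two in the digits of $s$. So the weight is a fixed linear combination of values computed in part 1 of the circuit. On $\mathcal T$, the value of a node is the sum of the coordinates of its edges that specify $1$. Therefore there is a linear function $\omega^*$ such that, for every $T\in\mathcal T$, the number $\omega^*(T)$ is the weight of the standard tour with the same input as $T$. By the claim, $\omega-\omega^*$ is nonnegative on $\mathcal T$ and vanishes precisely at the standard tours.
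\end{proof}

\subsection{Counting the facets}

Let $X(s,z,u)$ be the incidence vector of $T(s,z,u)$. We check the two conditions of Proposition~\ref{scheme}.

For (i), links are constant, and the edges of an input digit are local or blind. The edges of a gate in parts 1--3 are local, and those of a gate in part 4 are blind. A gate in part 5 combines $\iota(s)$ with a digit $y$ of $u$ or $v$. Each of its edges is a linear combination of $1$, $\iota(s)$, $y$ and $\iota(s)y$, which is allowed.

Now fix $s$. Whether the direct edge of a port $(j,\alpha',\beta')$ is used depends only on $z_j$. Every remaining edge meets some ring $\rho$ or is the direct edge of that ring. If $s$ is a layer and $\rho\in\{g+j,h-j\}$, then this $j$ is unique, and the use of the edge depends only on $z_j$. Otherwise its use is constant. So all these coordinates are local.

For (ii), the marked functions are values of nodes, and hence are linear in $X$. Moreover, the edges $e_{s_0,j}$ are distinct for distinct pairs $(s_0,j)$, so the coordinate of $X$ at $e_{s_0,j}$ is exactly $\mathbf 1[s=s_0]\,z_j$.

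By Propositions~\ref{scheme}, \ref{one} and~\ref{face}, some face of $Q_n$ has at least $(m!)^{|\mathcal L|}$ facets. Using \eqref{count} we conclude that
$$\log\phi_n\ge m|\mathcal L|(\log m-1)\ge\frac{n^2}2\big(\log n-5\log\log n\big)-O(n^2).$$
This completes the proof of Theorem~\ref{main}.

\section{A variation with directed tours}\label{directed}

Let $\vec Q_n\subset\mathbb R^{n(n-1)}$ be the asymmetric traveling salesman polytope, the convex hull of the directed Hamilton cycles on $n$ vertices. Let $\vec\phi_n$ be its number of facets. Here each long edge can serve in two layers, once in each direction, and this doubles the exponent.

\begin{theorem}
There is an absolute constant $c_1>0$ such that for all large $n$,
$$\left(\frac{c_1\,n}{\log^5n}\right)^{n^2}\le\vec\phi_n\le n^{n^2}.$$
\end{theorem}

\begin{proof}
The upper bound follows from Theorem~\ref{upper}. For the lower bound, append a bit $\epsilon$ to every element of $S$ and to every port. Whether $s$ is a layer does not depend on $\epsilon$. A port is open only if, in addition to the earlier conditions, its bit agrees with that of $s$. In a port with $\epsilon=1$ we place the upper end before the lower end along the spine. The standard tour crosses such a port by the same path as before, in the opposite direction. The size of the circuit grows by at most a constant factor, and the proof of Proposition~\ref{face} is unchanged. So the standard tours again correspond to the vertices of a face $F$ of $Q_n$.

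Forgetting directions is a linear map of $\vec Q_n$ onto $Q_n$, so the preimage of $F$ is a face of $\vec Q_n$. Links are untouched by Proposition~\ref{one} and belong to all our tours. Requiring one link to be traversed forward therefore gives a face $\vec F$, whose vertices correspond to the standard tours oriented along the spine.

In each step of Proposition~\ref{one}, the directed path through the new cycle is determined by the edge $e_i$ that it replaces and by the direction in which $e_i$ is traversed. So the indicator of each new arc is a sum of indicators of old arcs. Conversely, the indicator of either orientation of $e_i$ equals that of an orientation of $w_iy_i$. Hence $\vec F$ is affinely isomorphic to the convex hull of the oriented standard tours of $G$.

Let $X(s,z,u)$ be the arc incidence vector of such a tour. Links and edges inside gaps are only ever traversed forward. For fixed $s$, both the use and the direction of any other edge depend on at most one $z_j$. So condition (i) of Proposition~\ref{scheme} holds as before. The edge $e_{s,j}$ is traversed from its lower ring to its upper ring if $\epsilon=0$, and the other way if $\epsilon=1$. Thus distinct pairs $(s,j)$ give distinct arcs, and (ii) holds too. There are now twice as many layers as in \eqref{count}, and the bound follows.
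\end{proof}

\section{Open questions and a remark on coefficients}

Several questions remain.
\begin{itemize}
\item
Can the factor $\log^5n$ be removed from Theorem~\ref{main}? If so, does $\phi_n^{2/n^2}/n$ converge?
\item
Our inequalities are explicit on a face of $Q_n$, but we only prove the existence of their extensions to facets of $Q_n$. Is there a comparably large family of facets whose coefficients are all given by a simple rule?
\item
Theorem~\ref{upper} shows that the convex hull of the Latin squares of order $n$, viewed as $n\times n\times n$ arrays of zeros and ones, has at most $n^{(2+o(1))n^3}$ facets. Is this the right exponent?
\end{itemize}

Theorem~\ref{main} also says something about a typical facet. A facet is determined by the left-hand side of any inequality that defines it. So at most $(2B+1)^{\binom n2}$ facets of $Q_n$ can be defined with integer coefficients of absolute value at most $B$. For $B=n/\log^6n$ this is $o(\phi_n)$. Hence for almost every facet, every defining inequality with integer coefficients has a coefficient of absolute value greater than $n/\log^6n$. We do not know whether coefficients of polynomial size suffice for almost every facet.

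\end{document}
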